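\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}
\newcommand{\be}[1]{\begin{equation}\label{#1}}
\newcommand{\ee}{\end{equation}}

\title[Resonances of bodies of revolution]{The sharp lower bound on the number of resonances of a body of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider scattering in odd dimension $n\ge3$ by an obstacle of positive volume that is invariant under a circle of rotations. We prove that it has at least $cr^n$ resonances of modulus at most $r$, which is the order of Melrose's upper bound, and that this many lie in every angle around the real axis. No convexity, trapping or genericity condition is imposed. The same holds for invariant sound speeds and metrics, possibly discontinuous, that change the volume.
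\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the number of scattering resonances of a bounded body in $\R^n$, with $n\ge3$ odd. Waves outside such a body escape to infinity, and the role of the eigenfrequencies is played by complex numbers, the resonances. Their real parts are frequencies of oscillation and their imaginary parts are rates of decay. A long standing problem is whether their number grows at the rate that Weyl's law prescribes for eigenvalues. We show that it does for all bodies of revolution. For the background, and for the history of the counting problem, see \cite{DZ,Z17}.

Let $\Ob\subset\R^n$ be a compact set, possibly empty, such that $\Omega=\R^n\setminus\Ob$ is connected. Let $\rho(x)$ be a function and $A(x)$ a real symmetric matrix, both measurable, bounded and uniformly positive, with $\rho=1$ and $A=\Id$ for large $|x|$. We consider the operator
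\be{P}
P=-\rho^{-1}\nabla\cdot A\nabla\quad\text{in $\mathcal H=L^2(\Omega;\,\rho\,\d x)$},
\ee
defined by the quadratic form $\int A\nabla u\cdot\nabla\bar u\,\d x$. The form domain is either $H_0^1(\Omega)$ (the Dirichlet problem) or $H^1(\Omega)$ (the Neumann problem). In the second case we assume that $\Omega$ is a Lipschitz domain. Classical obstacle scattering corresponds to $\rho=1$, $A=\Id$.

The resolvent $R(\lambda)=(P-\lambda^2)^{-1}:\mathcal H_{\rm comp}\to\mathcal H_{\rm loc}$ continues meromorphically from $\Im\lambda>0$ to $\C$. We denote its nonzero poles, repeated according to multiplicity, by $\lambda_j$, and we set
\[
N(r)=\#\{j;\;|\lambda_j|\le r\},\qquad N(r,\theta)=\#\{j;\;|\lambda_j|\le r,\ |\arg\lambda_j|\le\theta\}.
\]
Melrose \cite{M84} proved for obstacles that
\be{upper}
N(r)\le C(1+r)^n.
\ee
This was extended to potentials in \cite{Z89b}, and to general compactly supported perturbations in \cite{SZ91,V}.

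Much less is known in the opposite direction. For the ball, $N(r)\sim Cr^n$, by the asymptotics of the zeros of the Hankel functions \cite{Z89a,St06}. For a general smooth obstacle, Lax and Phillips \cite{LP} found $cr^{n-1}$ resonances on the imaginary axis, and bounds of the same order follow from the Poisson formula \cite{SZ94}. Near the real axis, a strictly convex obstacle with pinched curvatures has bands of resonances, each with a counting function of order $r^{n-1}$ \cite{SZ99}. Two strictly convex bodies produce strings of resonances parallel to the real axis \cite{Ik,Ge}, each with a counting function of order $r$. The order $r^n$ has been reached under strong trapping assumptions \cite{PZ,St99}, for strictly convex transparent obstacles \cite{CPV}, and for generic potentials \cite{CH,DV,Cu}. On the other hand, there are complex potentials with no resonances at all \cite{C06}. We know of no published proof that \eqref{upper} is sharp even for a spheroid, or for a pair of balls.

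The parity of the dimension is a source of the difficulty. When $n$ is even, the volume of the obstacle contributes a term $t^{-n}$ to the wave trace, and Christiansen \cite{C17} used it to obtain a sharp lower bound for all smooth obstacles. When $n$ is odd, the Weyl density $\vol(\Ob)|k|^{n-1}$ is a polynomial in the frequency $k$. Its Fourier transform is then supported at $t=0$, and the Poisson formula, which holds for $t\ne0$, does not see it.

Our observation is that a rotational symmetry splits this polynomial into pieces that are not analytic. Let $b$ be the largest distance from the obstacle to the axis. A wave with angular momentum $m$ and frequency $k<m/b$ passes outside the obstacle, while for $k>m/b$ it may hit it. The part of the Weyl density carried by $m$ therefore vanishes below the threshold $k=m/b$ and does not vanish above it. Each value of $m$ is a scattering problem of its own, with its own Poisson formula, and such a threshold must be caused by resonances near $m/b$. Since there are about $r$ values of $m$, each with a Weyl term of order $r^{n-1}$, we obtain the order $r^n$.

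The principle that an analytic singularity of a phase space volume produces the maximal number of resonances is due to Sj\"ostrand \cite{Sj}, who proved it for semiclassical Schr\"odinger operators. It gives nothing when applied directly to \eqref{P}, whose symbol is homogeneous. Here the angular momentum supplies the missing potential.

\section{Main results}\label{sec_main}
Let $J\ne0$ be a real antisymmetric $n\times n$ matrix with $e^{2\pi J}=\Id$. We assume from now on that the scatterer is invariant under the rotations $e^{\varphi J}$:
\be{sym}
e^{\varphi J}\Ob=\Ob,\quad \rho(e^{\varphi J}x)=\rho(x),\quad A(e^{\varphi J}x)=e^{\varphi J}A(x)e^{-\varphi J},\qquad\varphi\in\R.
\ee
Only one circle of symmetries is required, whatever the dimension. Let $X(x)=Jx$ be the generating vector field. If $n=3$, then \eqref{sym} describes a body of revolution, and we normalize $J$ so that $|X(x)|$ is the distance from $x$ to the axis.

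For $m=0,1,2,\dots$, let $\Pi_m$ be the orthogonal projection onto the span of the functions with $u(e^{\varphi J}x)=e^{\pm\i m\varphi}u(x)$. It is an average over the circle, so it also acts on $\mathcal H_{\rm comp}$ and $\mathcal H_{\rm loc}$. The multiplicity of a resonance $\lambda_0\ne0$ is the rank of
\[
\pi_{\lambda_0}=\oint_{\lambda_0}R(\lambda)\lambda\,\d\lambda .
\]
This operator commutes with the rotations. Its range is a finite dimensional representation of the circle, hence $\rank\pi_{\lambda_0}=\sum_m\rank\pi_{\lambda_0}\Pi_m$. We can therefore attach an angular momentum $m_j$ to each $\lambda_j$, in such a way that the pair $(\lambda_0,m)$ occurs $\rank\pi_{\lambda_0}\Pi_m$ times.

Fix $R_0$ so that $\Ob$ and the supports of $\rho-1$ and $A-\Id$ lie in the open ball $B(0,R_0)$, and set $B=B(0,R_0+2)$. Let $g=\rho A^{-1}$ be the travel time metric, so that
\[
|X|_g^2=\rho\,A^{-1}X\cdot X,\qquad \d V_g=\rho^{n/2}(\det A)^{-1/2}\,\d x .
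\]
We compare the distribution of the lengths of the orbits with the Euclidean one, by means of the real measure $\eta$ on $[0,\infty)$ given by
\be{eta}
\int F(s)\,\d\eta(s)=\int_{\Omega\cap B}F(|X|_g)\,\d V_g-\int_BF(|X|)\,\d x .
\ee
This measure does not depend on $R_0$. It has compact support, and $\eta(\{0\})=0$ because $X\ne0$ almost everywhere. Our only assumption, besides \eqref{sym}, is that
\be{cond}
\eta\ne0 .
\ee
It holds in particular when the scatterer changes the volume, that is, when $\vol_g(\Omega\cap B)\ne\vol(B)$. Under \eqref{cond}, we set
\[
b=\max\supp\eta>0 .
\]

\medskip
\textbf{Example 1.} Let $\rho=1$ and $A=\Id$. Then $-\eta$ is the image of the Lebesgue measure on $\Ob$ under $x\mapsto|X(x)|$. Condition \eqref{cond} says that $\Ob$ has positive volume, and for $n=3$ the number $b$ is the (essential) equatorial radius of $\Ob$. This covers spheroids, finite cylinders and cones, solid tori, Helmholtz resonators of revolution, and any two balls of arbitrary radii. In the Dirichlet case, no regularity of $\Ob$ is needed.

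\medskip
\textbf{Example 2.} Let $\Ob=\emptyset$ and $P=-c^2(x)\Delta$, with an invariant sound speed $c$ that may have jumps. The total mass of $\eta$ is $\int(c^{-n}-1)\,\d x$. Thus \eqref{cond} holds if $c-1$ has a fixed sign and is not zero almost everywhere. In particular, it holds for every homogeneous transparent body of revolution, whether the speed in it is lower or higher than the speed outside.

\medskip
For $\eps>0$, we count the resonances near the threshold by
\[
N_\eps(r)=\#\{j;\;|\lambda_j-r|<\eps r,\ |m_j-br|<\eps r\}.
\]

\begin{theorem}\label{thm1}
Let $n\ge3$ be odd, and assume \eqref{sym} and \eqref{cond}. Then
\be{box}
\liminf_{r\to\infty}r^{-n}N_\eps(r)>0\quad\text{for every $\eps>0$}.
\ee
In particular, for every $\theta>0$ there is $c_\theta>0$ such that for all large $r$,
\be{lower}
c_\theta r^n\le N(r,\theta)\le N(r)\le Cr^n .
\ee
\end{theorem}

For obstacles, we can also estimate how the constant depends on the angle.

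\begin{theorem}\label{thm2}
In the situation of Example~1, assume that there are $c>0$ and $\beta>0$ such that
\be{beta}
\vol\{x\in\Ob;\;|X(x)|\ge b-u\}\ge cu^\beta\quad\text{for all small $u>0$}.
\ee
Then for every $\alpha>\beta+(n-1)/2$ there is $c_\alpha>0$ such that
\be{angle}
\liminf_{r\to\infty}r^{-n}N(r,\theta)\ge c_\alpha\theta^\alpha,\qquad0<\theta\le1 .
\ee
\end{theorem}

\begin{remark}
A body of revolution in $\R^3$ with $C^2$ boundary satisfies \eqref{beta} with $\beta=3/2$. Indeed, its meridian section contains a disc tangent to the line at distance $b$ from the axis. Hence \eqref{angle} holds for every $\alpha>5/2$. For smooth strictly convex obstacles there is the upper bound $N(r,\theta)\le C\theta^{3/2}r^n$, $r\ge r(\theta)$, see \cite{SZ93}. We do not claim that our power of $\theta$ is optimal, since we count only the resonances related to the equator.
\end{remark}

\begin{remark}
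Condition \eqref{cond} cannot simply be dropped. The pull-back of the Euclidean Laplacian by a diffeomorphism that commutes with the rotations, and equals the identity for large $|x|$, satisfies \eqref{sym} and has no resonances.
\end{remark}

\begin{remark}
The proof uses the exact symmetry in an essential way. We do not settle the problem for obstacles without a circle of symmetries, and we do not prove that $r^{-n}N(r)$ has a limit.
\end{remark}

\section{Preliminaries}\label{sec_prel}
We will apply the Poisson formula to auxiliary operators that are not local, so we need it in the black box setting of \cite{SZ91}. Let
\[
\mathcal K=\mathcal K_0\oplus L^2(\{|x|>R_0\})
\]
be a Hilbert space. For $r\ge R_0$, let $\chi_r$ be the orthogonal projection onto $\mathcal K_0\oplus L^2(\{R_0<|x|<r\})$. We call a self-adjoint operator $Q\ge0$ in $\mathcal K$ a black box operator if the following holds.
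\begin{itemize}
\item[(i)] For $u\in D(Q)$, the restriction of $u$ to $\{|x|>R_0\}$ is in $H^2$, and $Qu=-\Delta u$ there. Every function in $H^2(\{|x|>R_0\})$ vanishing near $|x|=R_0$ belongs to $D(Q)$.
\item[(ii)] The operator $\chi_{R_0}(Q+\i)^{-1}$ is compact.
\item[(iii)] The reference operator $Q^\sharp$, obtained by restricting $Q$ to $B$ with the Dirichlet condition on $\partial B$, has $O(r^n)$ eigenvalues in $[0,r^2]$, as $r\to\infty$.
\end{itemize}
Condition (iii) is often stated with a torus in place of $B$. The two versions are equivalent by the minimax principle, see also \cite[\S2]{St06}. We write $P_0=-\Delta$ for the free operator in $L^2(\R^n)$.

Given $\phi\in C_0^\infty((0,\infty))$, set
\[
\hat\phi(\lambda)=\int e^{-\i\lambda t}\phi(t)\,\d t,\qquad f_\phi(k^2)=\hat\phi(k)+\hat\phi(-k)=2\int\phi(t)\cos(tk)\,\d t .
\]
The function $\hat\phi$ is rapidly decreasing in the closed half-plane $\Im\lambda\le0$.

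We use three known results.

\smallskip
\textit{The upper bound} \cite{SZ91,V}. The resolvent of a black box operator continues meromorphically to $\C$, and its poles satisfy \eqref{upper}.

\smallskip
\textit{The Poisson formula} \cite{SZ94,Z97}, extending \cite{BGR,M82}. Let $n$ be odd, let $Q$ be a black box operator, and let $\phi\in C_0^\infty((0,\infty))$. Then
\be{poisson}
\tr\big(f_\phi(Q)-(1-\chi_{R_0})f_\phi(P_0)(1-\chi_{R_0})\big)=\sum_{\lambda}\hat\phi(\lambda)+c_Q\hat\phi(0),
\ee
where the operator on the left is of trace class. The sum is over the nonzero poles of the continued resolvent, with multiplicities, including the real poles produced by embedded eigenvalues, if there are any. The constant $c_Q$ accounts for the origin, and its value will not matter.

\smallskip
\textit{Weyl's law for measurable coefficients} \cite{BS}. Let $U$ be a bounded open set, and let $\rho$ and the real symmetric matrix $\tilde A$ be measurable, bounded and uniformly positive in $U$. Consider the form $\int_U\tilde A\nabla u\cdot\nabla\bar u\,\d x$ on $H_0^1(U)$, in the space $L^2(U;\,\rho\,\d x)$. The number of its eigenvalues in $[0,r^2]$ is
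\be{weyl}
(2\pi)^{-n}\omega_nr^n\int_U\rho^{n/2}(\det\tilde A)^{-1/2}\,\d x+o(r^n),
\ee
where $\omega_n$ is the volume of the unit ball. If $U$ is Lipschitz, the same is true on $H^1(U)$, and hence on any closed subspace between those two.

\smallskip
The operator $P$ is a black box operator. Indeed, (i) follows from elliptic regularity, (ii) from Rellich's theorem, and (iii) from \eqref{weyl}. The next lemma isolates one angular momentum.

\begin{lemma}\label{lemma_Q}
For each $m$, the operator
\[
Q_m=P|_{\Pi_m\mathcal H}\oplus P_0|_{(1-\Pi_m)L^2(\R^n)}
\]
is a black box operator. Its nonzero resonances are the $\lambda_j$ with $m_j=m$, and
\be{Qsharp}
Q_m^\sharp=P^\sharp\Pi_m\oplus P_0^\sharp(1-\Pi_m).
\ee
\end{lemma}

\begin{proof}
The projection $\Pi_m$ commutes with $P$, with $P_0$, and with multiplication by functions of $|x|$. Moreover, its actions on $\mathcal H$ and on $L^2(\R^n)$ coincide in $\{|x|>R_0\}$. Hence $Q_m$ is self-adjoint and nonnegative in $\mathcal K_0\oplus L^2(\{|x|>R_0\})$, where
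\[
\mathcal K_0=\Pi_mL^2(\Omega\cap B(0,R_0);\,\rho\,\d x)\oplus(1-\Pi_m)L^2(B(0,R_0)).
\]
In $\{|x|>R_0\}$, the projection $\Pi_m$ preserves $H^2$ and commutes with $\Delta$. Thus (i) and (ii) follow from the same properties of $P$ and $P_0$. The Dirichlet condition on $\partial B$ is also preserved by $\Pi_m$, which gives \eqref{Qsharp} and then (iii). Finally, the continued resolvent of $Q_m$ is the direct sum of $R(\lambda)\Pi_m$ and a part of the free resolvent, and the latter is entire for odd $n\ge3$.
\end{proof}

\section{The trace formula at large angular momenta}\label{sec_trace}

\subsection{The Poisson formula for one angular momentum}
Choose an orthonormal basis $e_i$ of joint eigenfunctions of $P^\sharp$ and the rotations:
\[
P^\sharp e_i=k_i^2e_i,\qquad e_i(e^{\varphi J}x)=e^{\pm\i l_i\varphi}e_i(x),\qquad k_i\ge0,\quad l_i\in\{0,1,\dots\}.
\]
Let $(k_i^0,l_i^0)$ be the corresponding sequence for $P_0^\sharp$.

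\begin{proposition}\label{pr_poisson}
Let $\phi\in C_0^\infty((0,1))$ and $\hat\phi(0)=0$. Then for each $m$,
\be{poisson_m}
\sum_{m_j=m}\hat\phi(\lambda_j)=\sum_{l_i=m}f_\phi(k_i^2)-\sum_{l_i^0=m}f_\phi\big((k_i^0)^2\big).
\ee
\end{proposition}

\begin{proof}
Write $f=f_\phi$, $Q=Q_m$ and $\chi=\chi_{R_0+1}$. In $\{|x|>R_0\}$, waves travel with speed one. During the time $|t|<1$, a wave with Cauchy data in the range of $1-\chi$ does not reach $|x|=R_0$, and a wave with Cauchy data in the range of $\chi$ does not reach $\partial B$. Therefore,
\be{fs}
\begin{aligned}
f(Q)(1-\chi)&=f(P_0)(1-\chi),&\quad f(Q^\sharp)\chi&=f(Q)\chi,\\
f(Q^\sharp)(1-\chi)&=f(P_0^\sharp)(1-\chi),& f(P_0^\sharp)\chi&=f(P_0)\chi .
\end{aligned}
\ee
The kernel of $f(P_0)$ is smooth, and by Huygens' principle it vanishes on the diagonal. The compressions of $f(P_0)$ to balls and to spherical shells thus have trace zero. By the first identity in \eqref{fs}, the left side of \eqref{poisson} is then $\tr(\chi f(Q)\chi)$. By the other three identities,
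\[
\tr f(Q^\sharp)-\tr f(P_0^\sharp)=\tr(\chi f(Q)\chi)-\tr(\chi f(P_0)\chi)=\tr(\chi f(Q)\chi).
\]
By \eqref{Qsharp}, the left side of the last formula is the right side of \eqref{poisson_m}. It remains to apply \eqref{poisson} and Lemma~\ref{lemma_Q}.
\end{proof}

\subsection{The Weyl density}
To a real measure $\eta$ on $[0,\infty)$, with compact support and $\eta(\{0\})=0$, we associate the function
\be{w}
w(y)=c_n\int_{s>y}(s^2-y^2)^{\frac{n-3}2}s^{2-n}\,\d\eta(s),\quad y>0,\qquad c_n=2(2\pi)^{-n}|S^{n-2}| .
\ee

\begin{lemma}\label{lemma_w}
We have $w\in L^1(0,\infty)$. If $\eta\ne0$ and $b=\max\supp\eta$, then $w=0$ on $[b,\infty)$, and $w$ does not vanish almost everywhere on any interval $(b',b)$ with $0<b'<b$.
\end{lemma}

\begin{proof}
The integral of $(s^2-y^2)^{(n-3)/2}s^{2-n}$ over $0<y<s$ is at most one, which proves the first claim. It is clear that $w=0$ on $[b,\infty)$. Let $\tilde\eta$ be the image of $s^{2-n}\d\eta(s)$ under $s\mapsto s^2$. It is a locally finite measure on $(0,\infty)$. Since $p=(n-3)/2$ is a nonnegative integer, \eqref{w} gives
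\[
(-\partial_\tau)^{p+1}\big[w(\sqrt\tau)\big]=c_n\,p!\,\tilde\eta\quad\text{in $\mathcal D'((0,\infty))$}.
\]
If $w=0$ almost everywhere on $(b',\infty)$, then $\eta=0$ on $(b',\infty)$, contrary to $b\in\supp\eta$.
\end{proof}

The next statement is a Weyl law for the joint spectrum. For smooth commuting operators such laws are classical, see \cite{CdV}. We give a short proof that works for rough coefficients and domains.

\begin{proposition}\label{pr_weyl}
Let $F(k,m)$ be continuous on $[0,\infty)^2$, vanish for large $m$, and satisfy $|F(k,m)|\le C(1+k)^{-n-1}$. Then, with $\eta$ and $w$ given by \eqref{eta} and \eqref{w},
\be{joint}
\lim_{h\to0}h^n\Big(\sum_iF(hk_i,hl_i)-\sum_iF(hk_i^0,hl_i^0)\Big)=\int_0^\infty\!\!\int_0^\infty F(k,ky)\,k^{n-1}w(y)\,\d y\,\d k .
\ee
\end{proposition}

\begin{proof}
For $a\ge0$, consider the form
\[
q_a(u)=\int_{\Omega\cap B}\big(A\nabla u\cdot\nabla\bar u+a\rho\,|X\cdot\nabla u|^2\big)\,\d x
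\]
on the form domain of $P^\sharp$. On that domain, $X\cdot\nabla$ coincides with the generator of the unitary group of rotations in $L^2(\Omega\cap B;\,\rho\,\d x)$, so it is skew-symmetric. Since $X\cdot\nabla e_i=\pm\i l_ie_i$, the functions $e_i$ form a basis of eigenfunctions of $q_a$, with eigenvalues $k_i^2+al_i^2$. The matrix of $q_a$ is $\tilde A=A+a\rho XX^T$, and
\[
\det\tilde A=(1+a|X|_g^2)\det A .
\]
By \eqref{weyl},
\[
r^{-n}\,\#\{i;\;k_i^2+al_i^2\le r^2\}\longrightarrow(2\pi)^{-n}\omega_n\int_{\Omega\cap B}(1+a|X|_g^2)^{-1/2}\,\d V_g .
\]
Integrating this against a Gaussian, we get
\be{lim1}
h^n\sum_iF(hk_i,hl_i)\longrightarrow(2\pi)^{-n}\int_{\Omega\cap B}\int_{\R^n}F\big(|\xi|,|X|_g|\xi_1|\big)\,\d\xi\,\d V_g
\ee
for $F=e^{-t(k^2+am^2)}$, $t>0$, $a>0$. The linear combinations of those functions are dense in the space of the continuous functions on $[0,\infty)^2$ vanishing at infinity, by the Stone--Weierstrass theorem. If $F$ is continuous with compact support, approximate $e^{k^2+m^2}F$ uniformly by such combinations and multiply back by $e^{-k^2-m^2}$. This proves \eqref{lim1} for that $F$. The bound $h^n\#\{i;\;hk_i\le r\}\le C(h+r)^n$ then extends \eqref{lim1} to all $F$ as in the proposition.

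The same argument applies to $P_0^\sharp$. By \eqref{eta}, the left side of \eqref{joint} therefore equals
\[
(2\pi)^{-n}\int\!\!\int_{\R^n}F(|\xi|,s|\xi_1|)\,\d\xi\,\d\eta(s)
=c_n\int\!\!\int_0^\infty\!\!\int_0^1F(k,ksu)\,k^{n-1}(1-u^2)^{\frac{n-3}2}\,\d u\,\d k\,\d\eta(s).
\]
The substitution $y=su$ completes the proof.
\end{proof}

For a real continuous function $\psi$ with compact support in $(0,\infty)$, we set
\be{W}
W_\psi(k)=|k|^{n-1}\int_0^\infty\psi(|k|y)\,w(y)\,\d y,\qquad k\in\R .
\ee
This is the part of the Weyl density carried by the angular momenta selected by $\psi$. It is continuous, and $|W_\psi(k)|\le C\|\psi\|_\infty|k|^{n-1}$. Its key property, which follows from $w=0$ on $[b,\infty)$, is that for $0<\delta<1$,
\be{gap}
\supp\psi\subset\big(b(1-\delta),\infty\big)\quad\Longrightarrow\quad W_\psi(k)=0\ \text{ for $|k|\le1-\delta$}.
\ee

\subsection{Passing to the limit}
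On $Z=\{\Im\lambda\le0\}\times[0,\infty)$, define the measures
\[
\mu_h=h^n\sum_j\delta_{(h\lambda_j,hm_j)},\qquad0<h\le1 .
\]
By \eqref{upper},
\be{tail}
\mu_h(\{|\lambda|\le r\})\le C(h+r)^n .
\ee
Hence every sequence $h\to0$ has a subsequence along which $\mu_h$ converges, on continuous functions with compact support, to a positive Radon measure $\mu$. We call any such $\mu$ a \emph{limit measure}. For every relatively open $U\subset Z$ we have $\mu(U)\le\liminf\mu_h(U)$ along that subsequence. In particular,
\be{growth}
|\mu|(\{|\lambda|<r\})\le Cr^n,\qquad r>0,
\ee
with the same constant for all limit measures.

\begin{proposition}\label{pr_limit}
Let $\mu$ be a limit measure, let $\psi$ be as in \eqref{W}, and let $M\ge n+3$ be an integer. Then
\be{cauchy}
\int_\R\frac{k\,W_\psi(k)}{(k-z)^M}\,\d k=\int_Z\frac{\lambda\,\psi(m)}{(\lambda-z)^M}\,\d\mu(\lambda,m),\qquad\Im z>0 .
\ee
\end{proposition}

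\begin{proof}
Let $\phi\in C_0^\infty((0,\infty))$ with $\hat\phi(0)=0$. For small $h$, the function $h^{-1}\phi(t/h)$ is supported in $(0,1)$, and its Fourier transform is $\hat\phi(h\lambda)$. Insert it in \eqref{poisson_m}, multiply by $h^n\psi(hm)$, and sum over $m$. Only finitely many $m$ contribute, and we get
\[
\int_Z\hat\phi(\lambda)\psi(m)\,\d\mu_h=h^n\Big(\sum_iF(hk_i,hl_i)-\sum_iF(hk_i^0,hl_i^0)\Big),
\]
where $F(k,m)=(\hat\phi(k)+\hat\phi(-k))\psi(m)$. We can pass to the limit on the left by \eqref{tail} and the rapid decay of $\hat\phi$, and on the right by Proposition~\ref{pr_weyl}. The result is
\be{limit}
\int_Z\hat\phi(\lambda)\psi(m)\,\d\mu=\int_\R\hat\phi(k)W_\psi(k)\,\d k .
\ee

Fix $z$ with $\Im z>0$, and let $\Phi(t)=t^{M-1}e^{\i zt}$ for $t>0$, and $\Phi(t)=0$ for $t\le0$. Then
\[
\hat\Phi(\lambda)=\frac{(M-1)!}{\i^M(\lambda-z)^M},\qquad\Im\lambda\le0 .
\]
The function $\Phi$ belongs to the Sobolev space $W^{M-1,1}(\R)$. By translating it to the right, truncating and mollifying, we find $\Phi_\nu\in C_0^\infty((0,\infty))$ converging to $\Phi$ in that space. Integration by parts shows that
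\[
|\hat\Phi_\nu(\lambda)-\hat\Phi(\lambda)|\le C(1+|\lambda|)^{1-M}\|\Phi_\nu-\Phi\|_{W^{M-1,1}},\qquad\Im\lambda\le0 .
\]
Apply \eqref{limit} to $\phi=\Phi_\nu'$, for which $\hat\phi=\i\lambda\hat\Phi_\nu$. Since $M-2\ge n+1$, the function $(1+|\lambda|)^{2-M}$ is integrable with respect to both $\mu$ and $|W_\psi|\,\d k$. Letting $\nu\to\infty$ gives \eqref{cauchy}.
\end{proof}

\section{Proof of the main results}\label{sec_proof}
We first show that \eqref{cauchy} forces $\mu$ to have mass at the threshold. We allow signed measures, in view of the application in section~\ref{sec_inv}. Set
\[
U_\eps=\{(\lambda,m)\in Z;\;|\lambda-1|<\eps,\ |m-b|<\eps\}.
\]

\begin{proposition}\label{pr_supp}
Let $\eta\ne0$ be a real measure on $[0,\infty)$ with compact support and $\eta(\{0\})=0$. Let $b=\max\supp\eta$, and define $W_\psi$ by \eqref{w} and \eqref{W}. Assume that a real Radon measure $\mu$ on $Z$ satisfies \eqref{growth}, and satisfies \eqref{cauchy} with $M=n+3$ for all $\psi$. Then $|\mu|(U_\eps)>0$ for every $\eps>0$.
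\end{proposition}

\begin{proof}
Suppose that $|\mu|(U_\eps)=0$ for some $\eps\in(0,1)$. Fix $0<\delta<\min(\eps,\eps/b)$, and let $\psi$ be supported in the interval $I=(b(1-\delta),b(1+\delta))$. Denote the left side of \eqref{cauchy} by $G(z)$, and the right side by $H(z)$.

The measure $\psi(m)\,\d\mu$ has no mass over the disc $D=\{|\lambda-1|<\eps\}$, so the integral $H$ defines a holomorphic function in $D$. By \eqref{gap}, the integral $G$ defines a holomorphic function in the slit disc $D\setminus[1-\delta,\infty)$. This set is connected because $\delta<\eps$. Since $G=H$ in the upper half of $D$, we have $G=H$ in the whole slit disc. Hence the boundary values of $G$ on $(1-\eps,1+\eps)$ from above and from below coincide. On the other hand, by the jump formula for the Cauchy integral,
\[
G(k+\i0)-G(k-\i0)=\frac{2\pi\i}{(M-1)!}\,\partial_k^{M-1}\big(kW_\psi(k)\big)
\]
in the sense of distributions. Therefore $kW_\psi(k)$ is a polynomial on $(1-\eps,1+\eps)$. By \eqref{gap}, that polynomial vanishes on $(1-\eps,1-\delta)$, so it is zero. In particular,
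\[
0=W_\psi(1)=\int\psi(y)w(y)\,\d y .
\]
This holds for every $\psi$ supported in $I$. Thus $w=0$ almost everywhere in $I$, which contradicts Lemma~\ref{lemma_w}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\ell(\eps)$ be the lower limit in \eqref{box}. Note that $r^{-n}N_\eps(r)=\mu_{1/r}(U_\eps)$. Choose a sequence $r\to\infty$ along which the lower limit is attained, and then a subsequence along which $\mu_{1/r}$ converges. We obtain a limit measure $\mu$ with
\be{ell}
\mu(U_\eps)\le\ell(\eps).
\ee
By Propositions \ref{pr_limit} and \ref{pr_supp}, $\mu(U_\eps)>0$. This proves \eqref{box}.

If $0<\theta\le1$ and $\eps=\theta/2$, then the disc $|\lambda-r/2|<\eps r/2$ lies in $\{|\lambda|\le r,\ |\arg\lambda|\le\theta\}$. Hence $N(r,\theta)\ge N_\eps(r/2)$, and \eqref{lower} follows from \eqref{box} and \eqref{upper}.
\end{proof}

For an obstacle, $W_\psi$ has a fixed sign when $\psi\ge0$, and we can replace the analytic continuation by an estimate.

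\begin{proof}[Proof of Theorem~\ref{thm2}]
Set $\gamma=\beta+(n+1)/2$. Choose $\sigma>0$ with $(1+\sigma)\gamma=\alpha+1$, and then an integer $M\ge n+3$ with $\sigma M>\alpha+1$. Let $\delta=\eps^{1+\sigma}$, where $\eps\in(0,1/3)$ is so small that $b\delta<\eps$ and $(M+2)\delta\le\eps/2$. Let $\mu$ be a limit measure satisfying \eqref{ell}. The positive constants $c$ and $C$ below do not depend on $\eps$.

Take $0\le\psi\le1$, supported in $(b(1-\delta),b(1+\delta))$ and equal to $1$ on the interval $I_0=[b(1-\delta/2),b(1-\delta/4)]$. Since $\eta\le0$, we have $w\le0$ and $W_\psi\le0$. Keeping only $s\ge b(1-\delta/8)$ in \eqref{w}, and using \eqref{beta}, we get
\[
|w(y)|\ge c\,\delta^{\frac{n-3}2+\beta}\quad\text{for $0<y\le b(1-\delta/4)$}.
\]
For $k\ge1$, formula \eqref{W} gives $|W_\psi(k)|\ge\int_{I_0}|w(m/k)|\,\d m$. Therefore,
\be{mass}
\int_1^{1+\delta}|W_\psi(k)|\,\d k\ge c\,\delta^\gamma .
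\ee

We apply \eqref{cauchy} at the point
\[
z=1-(M+1)\delta+\i\delta,
\]
for which $|z-1|\le\eps/2$. Consider the left side first. The half-line $k<0$ contributes $O(1)$, and the interval $[0,1-\delta]$ contributes nothing, by \eqref{gap}. For $k\ge1-\delta$, we have $|\arg(k-z)|\le1/M$, hence $\Re\,(k-z)^{-M}\ge\frac12|k-z|^{-M}$. Moreover, $|k-z|\le(M+3)\delta$ on $[1,1+\delta]$. Since $W_\psi$ does not change sign, \eqref{mass} shows that the modulus of the left side is at least $c\,\delta^{\gamma-M}-C$.

On the right side, $|\lambda-z|\ge\delta$ everywhere on $Z$, so the set $|\lambda-1|<\eps$ contributes at most $2\delta^{-M}\mu(U_\eps)$. If $|\lambda-1|\ge\eps$, then
\[
|\lambda-z|\ge\tfrac12|\lambda-1|\ge\tfrac16\eps(1+|\lambda|),
\]
and by \eqref{growth} this set contributes at most $C\eps^{-M}$. Comparing the two sides, we obtain
\be{ell2}
\ell(\eps)\ge\mu(U_\eps)\ge c\,\delta^\gamma-C(\delta/\eps)^M=c\,\eps^{\alpha+1}-C\eps^{\sigma M}\ge\tfrac c2\,\eps^{\alpha+1}
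\ee
for all small $\eps$.

Finally, let $\eps=\theta/3$, and let $r_p=(\frac12+2p\eps)r$ for the integers $p$ with $0\le p\le1/(8\eps)$. The discs $|\lambda-r_p|<\eps r_p$ are disjoint, and they lie in $\{|\lambda|\le r,\ |\arg\lambda|\le\theta\}$. There are at least $1/(8\eps)$ of them, and $r_p\ge r/2$. Hence
\[
\liminf_{r\to\infty}r^{-n}N(r,\theta)\ge\frac{2^{-n}}{8\eps}\,\ell(\eps).
\]
Together with \eqref{ell2}, this proves \eqref{angle} for small $\theta$. The remaining values of $\theta$ follow by monotonicity.
\end{proof}

\section{The resonances near the real axis recover the profile}\label{sec_inv}
The same argument shows that the resonances in an arbitrarily thin angle, together with their angular momenta, determine the measure $\eta$. This is not needed for the results above. It is a counterpart, in scattering theory, of the inverse results for the equivariant spectrum of a compact manifold, see \cite{DGS}.

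\begin{theorem}\label{thm3}
Let $P_1$ and $P_2$ be two operators of the form \eqref{P} satisfying \eqref{sym}, and let $\eta_1$ and $\eta_2$ be their measures \eqref{eta}. Let $\theta>0$. Assume that the two families of pairs $(\lambda_j,m_j)$ with $|\arg\lambda_j|\le\theta$ coincide, with multiplicities, after removing from each a subfamily with $o(r^n)$ members in $|\lambda|\le r$. Then $\eta_1=\eta_2$.
\end{theorem}

\begin{proof}
Take limit measures $\mu^{(1)}$ and $\mu^{(2)}$ of the two operators along the same sequence $h\to0$. By assumption, $\mu=\mu^{(1)}-\mu^{(2)}$ vanishes over the open angle $\{\lambda\ne0,\ |\arg\lambda|<\theta\}$. The identity \eqref{cauchy} is linear in the pair $(\eta,\mu)$, so it holds for $\mu$ and $\eta=\eta_1-\eta_2$. If $\eta\ne0$, this contradicts Proposition~\ref{pr_supp} for small $\eps$.
\end{proof}

\begin{remark}
For an obstacle of revolution in $\R^3$ we have $\d\eta=-2\pi sL(s)\,\d s$, where $L(s)$ is the length of the intersection of $\Ob$ with a line parallel to the axis at distance $s$ from it. The data in Theorem~\ref{thm3} thus determine $L$ almost everywhere, and in particular the volume and the equatorial radius. Among the obstacles for which those intersections are intervals centered on one plane orthogonal to the axis, they determine $\Ob$ up to a rigid motion and a set of measure zero. This class contains all convex bodies of revolution with an equatorial plane of symmetry.
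\end{remark}

\end{document}
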